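\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sgn}{sgn}

\title{Topological mixing for the sine-Gordon equation on two-dimensional tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the sine-Gordon flow on any flat two-dimensional torus is topologically mixing on $H^s\times H^{s-1}$ for $0\le s\le s_0$, where $s_0>0$ is an absolute constant. This establishes the quasi-ergodic hypothesis in these phase spaces: a generic solution comes arbitrarily close to every state. It follows that the flow has no nonconstant continuous conserved quantity there. More precisely, any two smooth states are joined by a solution of the unforced equation in every large time $T$, up to an error that is a negative power of $T$. The proof has three parts. Small free waves of high frequency are made to act as a prescribed control on the rest of the solution. A control that is small in the space-time Wiener algebra is shown to steer any smooth state to a vacuum. Finally, the resulting approximate orbit is shadowed by an exact one.
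\end{abstract}

\bigskip
\centerline{\bf AMS subject classifications}
\medskip
\centerline{35L71, 35B40, 37K99, 37B05, 93C20}

\section{Introduction}

Let $\T=\R^2/\Lambda$ be a flat torus, and let the real function $u$ solve the sine-Gordon equation
\begin{equation}\label{eq:SG}
u_{tt}-\Delta u+\sin u=0,\qquad x\in\T .
\end{equation}
We write $u[t]=(u(t),u_t(t))$ for the state at time $t$. The map $u\mapsto\sin u$ is Lipschitz on $L^2$. Hence \eqref{eq:SG} generates a global flow $\Phi_t$ of Lipschitz maps on each of the spaces
\[
\cH^s=H^s(\T)\times H^{s-1}(\T),\qquad 0\le s\le 1,
\]
and smooth data stay smooth. The equation is Hamiltonian. It conserves the energy, which is defined on $\cH^1$, and the momentum $\int u_t\nabla u$, which is defined on $\cH^{1/2}$. For $s<1/2$ neither quantity makes sense, and there is no evident restriction on where an orbit can go.

The quasi-ergodic hypothesis \cite{Ehrenfest} asserts that a Hamiltonian system has an orbit which is dense in the part of phase space allowed by its classical conservation laws. For \eqref{eq:SG} with $s<1/2$, this part is all of $\cH^s$. We prove the hypothesis for all sufficiently small $s\ge0$, in the stronger form of topological mixing (see Theorem~\ref{thm:mixing}). This rules out any continuous conserved quantity (see Corollary~\ref{cor:generic}). Both results follow from a quantitative connecting theorem (see Theorem~\ref{thm:connect}).

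In finite dimensions KAM theory provides robust counterexamples to the hypothesis; see \cite{Herman}. For nonlinear waves, questions of ergodicity and recurrence go back to \cite{FPU}. They motivated the construction of invariant Gibbs measures \cite{Friedlander,LRS,McKeanVaninsky}, and the related problem of energy transfer between frequencies appears in Bourgain's list \cite{Bourgain}.

For smooth small solutions of wave equations on higher-dimensional tori, much of what is known concerns stability. There are quasi-periodic solutions \cite{BertiBolle}, and Sobolev norms can be controlled over very long times \cite{FeolaMassetti}. The known instability results mostly describe special solutions near the origin. They include large growth of Sobolev norms for the cubic Schr\"odinger equation \cite{CKSTT,GuardiaKaloshin} and chaotic exchanges between finitely many modes for the resonant cubic wave equation \cite{GGMP}. Hani \cite{Hani} observed that instability near \emph{every} state would give generic unbounded orbits by a Baire argument, and he obtained such orbits for approximations of the cubic Schr\"odinger equation. None of these results allows both the initial and the final state to be prescribed. We know of no earlier work that produces a dense orbit for \eqref{eq:SG} on a torus.

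\begin{definition}
The flow is \emph{topologically mixing} on $\cH^s$ if, for any two nonempty open sets $\mathcal U_0,\mathcal U_1\subseteq\cH^s$, the set $\Phi_T(\mathcal U_0)$ meets $\mathcal U_1$ for all sufficiently large $T$.
\end{definition}

\begin{theorem}\label{thm:mixing}
There is an absolute constant $s_0>0$ such that, for every flat two-dimensional torus and every $0\le s\le s_0$, the flow of \eqref{eq:SG} is topologically mixing on $\cH^s$.
\end{theorem}

No smallness of the data and no arithmetic condition on the torus are assumed. For $s>0$ the nonlinear term is a compact map of the phase space, while the linear flow conserves the energy of every Fourier mode.

\begin{corollary}\label{cor:generic}
Let $0\le s\le s_0$.
\begin{enumerate}
\item For a dense $G_\delta$ set of data in $\cH^s$, every point of $\cH^s$ is an accumulation point of the orbit, both as $t\to+\infty$ and as $t\to-\infty$. In particular, a generic solution is recurrent and unbounded.
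\item Every continuous function $F:\cH^s\to\R$ that is nonincreasing along all solutions is constant.
\end{enumerate}
\end{corollary}

Smooth states are dense, so Theorem~\ref{thm:mixing} is an immediate consequence of the next statement.

\begin{theorem}\label{thm:connect}
There is an absolute constant $s_0>0$ with the following property. Let $U_0,U_1\in C^\infty(\T)\times C^\infty(\T)$. For every sufficiently large $T$ there is a smooth solution $u$ of \eqref{eq:SG} such that
\[
\|u[0]-U_0\|_{\cH^{s_0}}+\|u[T]-U_1\|_{\cH^{s_0}}\le T^{-1/1000}.
\]
\end{theorem}

Some upper bound on $s$ is necessary, since momentum excludes dense orbits for $s\ge1/2$. Our value of $s_0$ is very small, and we have not tried to optimize it. The connecting solutions have large energy, stored at high frequencies. We make no claim about dense orbits on a surface of finite energy, or about ergodicity of any measure.

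The proof looks for $u$ close to $v+w$, where $w$ is a small, rapidly oscillating solution of the linear wave equation. Since $\sin(v+w)=\im(e^{iw}e^{iv})$, the function $v$ feels $w$ through the local average of $e^{iw}$. We write this average as $\lambda+\zeta(t,x)$, with $\lambda$ constant, and arrive at the control system
\begin{equation}\label{eq:control}
v_{tt}-\Delta v+\im\big((\lambda+\zeta)e^{iv}\big)=0 .
\end{equation}
We can produce any $\zeta$ whose space-time Fourier coefficients have a small sum. The main difficulty is to steer \eqref{eq:control} under this constraint, because energy may drift to high frequencies, where the constraint is severe.

Several of the tools have a history. Resonant interaction of oscillations in semilinear hyperbolic equations is the subject of \cite{JMR}, and Christ \cite{Christ} used high-frequency resonances to imitate a forcing term in the Schr\"odinger equation. Steering by energy-decreasing feedback goes back to Jurdjevic and Quinn \cite{JQ}. Joly and Laurent \cite{JolyLaurent} combined damping, time reversal and connections between equilibria to control semilinear wave equations. Our shadowing argument uses the principle of Foias and Prodi \cite{FoiasProdi} that it suffices to stabilize finitely many modes.

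Section~\ref{sec:waves} constructs the wave $w$ from the control $\zeta$. Section~\ref{sec:relax} steers \eqref{eq:control} from an arbitrary smooth state to one of the \emph{vacua} $(2\pi j,0)$, $j\in\Z$. Section~\ref{sec:paths} joins the vacua by spatially homogeneous motions. Theorem~\ref{thm:connect} and Corollary~\ref{cor:generic} are proved in Section~\ref{sec:proof}, and Section~\ref{sec:open} collects open questions. The parameters are listed in Appendix~\ref{sec:parameters}.

\section{Free waves as a source of control}\label{sec:waves}

The torus carries its normalized measure, and $\Gamma$ is the lattice of frequencies $k$ of the characters $e^{ik\cdot x}$. Sobolev norms are defined with the weight $\langle k\rangle=(1+|k|^2)^{1/2}$, and $\Pi_Q$ is the projection onto the frequencies $\langle k\rangle\le Q$. The time $T$ is always taken sufficiently large. Multiplicative constants, including those implicit in $\lesssim$, may depend on the torus and on the fixed states, but not on $T$ or on $\lambda\in[\frac12,1]$. All exponents of $T$ are absolute.

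\subsection{Elementary estimates}

\begin{definition}
For a function $\zeta=\sum c_{\omega,k}e^{i(k\cdot x-\omega t)}$ on $(\R/T\Z)\times\T$, where $\omega\in\frac{2\pi}T\Z$ and $k\in\Gamma$, set
\[
\|\zeta\|_A=\sum|c_{\omega,k}|,\qquad
\|\zeta\|_{H^2_{t,x}}^2=T\sum(1+\omega^2+|k|^2)^2|c_{\omega,k}|^2 .
\]
Functions supported in $(0,T)\times\T$ are extended periodically.
\end{definition}

The Wiener norm $\|\cdot\|_A$ is submultiplicative. The Cauchy--Schwarz inequality gives, for $D\ge1$,
\begin{equation}\label{eq:wiener}
\|\zeta\|_A\lesssim\|\zeta\|_{H^2_{t,x}},\qquad
\sum_{|(\omega,k)|>D}|c_{\omega,k}|\lesssim D^{-1/2}\|\zeta\|_{H^2_{t,x}} .
\end{equation}
We also need Carlson's inequality: for $a\in C_c^\infty((0,T))$ and any real $\omega_0$,
\begin{equation}\label{eq:carlson}
\|a\|_A\lesssim\|a\|_{L^2(0,T)}^{1/2}\,\|a'-i\omega_0a\|_{L^2(0,T)}^{1/2}.
\end{equation}
To see this, let $\kappa=\|a'-i\omega_0a\|_{L^2}/\|a\|_{L^2}$. Poincar\'e's inequality gives $\kappa\ge\pi/T$, so that $\sum_\omega(\kappa^2+(\omega+\omega_0)^2)^{-1}\lesssim T/\kappa$. Now apply Cauchy--Schwarz with these weights.

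In two dimensions we have the standard inequalities
\begin{equation}\label{eq:sobolev}
\|f\|_{L^4}^2\lesssim\|f\|_{L^2}\|f\|_{H^1},\qquad
\|fg\|_{H^{1/2}}\lesssim\|f\|_{H^1}\|g\|_{H^1}.
\end{equation}
Finally, Strichartz's estimate \cite{Strichartz} bounds the $L^6(\R\times\R^2)$ norm of a free wave by the $\dot H^{1/2}\times\dot H^{-1/2}$ norm of its data. We combine it with finite speed of propagation, the embedding $W^{3/8,6}\subset L^\infty$ and Duhamel's formula. For an interval $I\ni t_0$ of length at most one, this gives
\begin{equation}\label{eq:strichartz}
\int_I\|z\|_{L^\infty}\,dt\lesssim\|z[t_0]\|_{\cH^{7/8}}+\int_I\|z_{tt}-\Delta z\|_{L^2}\,dt .
\end{equation}

\subsection{Prescribing the average of $e^{iw}$}

Let $J_m$ denote the Bessel functions, and set
\[
\eps=T^{-1/500},\qquad\lambda_T=e^{-\eps^2/2}J_0(\eps),\qquad
\cZ=\big\{\zeta:\ \|\zeta\|_A\le\eps^5,\ \|\zeta\|_{H^2_{t,x}}\le T^{30}\big\}.
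\]
Note that $\lambda_T\in[\frac12,1]$. The functions in $\cZ$ are complex valued, and $\cZ$ carries the $H^2_{t,x}$ topology.

\begin{proposition}\label{prop:waves}
There is an absolute constant $C_0$ such that the following holds for large $T$. There is a continuous map $\zeta\mapsto w$ from $\cZ$ to the real solutions of $w_{tt}=\Delta w$ with spatial frequencies $\langle k\rangle\le T^{C_0}$, such that for $0\le t\le T$,
\[
\|w[t]\|_{\cH^0}\le2\eps,\qquad
\|e^{iw(t)}-\lambda_T-\zeta(t)\|_{H^{-1}}\le T^{-18}.
\]
\end{proposition}

\begin{proof}
Put $N=10^4$, so that $\eps^N=T^{-20}$. We first solve the problem for a random model, and then replace the random phases by fast oscillations.

\medskip\noindent\textbf{Step 1. A Gaussian model.}
For $h=(h_1,h_2)$ define
\[
Z(h)=\frac1{2\pi}\int_0^{2\pi}\exp\Big(i\eps\cos\theta-\frac{\eps^2}2(1+h_1\cos\theta+h_2\cos2\theta)\Big)\,d\theta .
\]
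Then $Z(0)=\lambda_T$, and
\[
\partial_1Z(0)=-\frac{i\eps^2}2e^{-\eps^2/2}J_1(\eps)\sim-\frac{i\eps^3}4,\qquad
\partial_2Z(0)=\frac{\eps^2}2e^{-\eps^2/2}J_2(\eps)\sim\frac{\eps^4}{16}.
\]
The real map $h\mapsto(\re Z-\lambda_T,\im Z)$ extends holomorphically to $\C^2$. Its second derivatives are $O(\eps^4)$ on the unit polydisc, and the inverse of its differential at $0$ is $O(\eps^{-4})$. It therefore has a holomorphic local inverse $\Psi$ on a polydisc of radius $c\eps^4$. This inverse is real on real arguments, is bounded by $1$, and vanishes at $0$.

Truncate the Fourier series of $\zeta\in\cZ$ at $|(\omega,k)|\le T^{100}$. By \eqref{eq:wiener} the uniform error is $O(T^{-20})$. Insert the real and imaginary parts of the truncation into the Taylor polynomial of $\Psi$ of degree $N$. By Cauchy's estimates, the terms of degree $j$ in the Taylor series have Wiener norm at most $(j+1)(\eps/c)^j$. We obtain real trigonometric polynomials $h_1,h_2$, with frequencies at most $T^{101}$, such that
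\begin{equation}\label{eq:Zh}
\|h_1\|_A+\|h_2\|_A\lesssim\eps,\qquad |Z(h(t,x))-\lambda_T-\zeta(t,x)|\lesssim T^{-20}.
\end{equation}

\medskip\noindent\textbf{Step 2. Random phases.}
We can write
\[
h_1\cos\theta+h_2\cos2\theta=\sum_{j=1}^Jc_j\cos(m_j\theta+\vartheta_j),\qquad
\vartheta_j=k_j\cdot x-\omega_jt+\sigma_j .
\]
Here the list runs through all $m_j\in\{1,2\}$, all frequencies with $|(\omega_j,k_j)|\le T^{101}$, and all $\sigma_j\in\{0,\frac\pi2,\pi,\frac{3\pi}2\}$. The $c_j\ge0$ are the positive and negative parts of the real Fourier coefficients. They depend continuously on $\zeta$, and $\sum c_j\lesssim\eps$.

Add equal amounts to the coefficients of $\cos\theta$ and $\cos(\theta+\pi)$ to make $\sum c_j=1$. Then split each term into $\lceil T^{40}\rceil$ equal terms. We may thus assume
\[
\sum c_j=1,\qquad c_j\le T^{-40},\qquad J\le T^C,
\]
with a list $(m_j,\omega_j,k_j,\sigma_j)$ that does not depend on $\zeta$.

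For angles $\theta=(\theta_0,\dots,\theta_J)$ set
\[
W(t,x,\theta)=\eps\cos\theta_0+\sum_{j=1}^JX_j,\qquad
X_j=\eps\sqrt{c_j}\,\big(\cos\theta_j+\cos(m_j\theta_0-\theta_j+\vartheta_j)\big),
\]
and let $\EE$ denote the average over $\theta$. For fixed $\theta_0$ the $X_j$ are independent and centered, with variances $V_j=\eps^2c_j(1+\cos(m_j\theta_0+\vartheta_j))$. These variances add up to $\eps^2(1+h_1\cos\theta_0+h_2\cos2\theta_0)$. The conditional mean of $e^{iX_j}$ is $e^{-V_j/2}+O(c_j^{3/2})$. Multiplying over $j$ and averaging in $\theta_0$ gives the first of the bounds
\begin{equation}\label{eq:model}
|\EE e^{iW}-Z(h)|\lesssim\sum c_j^{3/2}\le T^{-20},\qquad
\EE W^{2N}\lesssim\eps^{2N}=T^{-40}.
\end{equation}
The second follows from Hoeffding's inequality, since $\sum\sup|X_j|^2\le4\eps^2$.

\medskip\noindent\textbf{Step 3. Choice of the frequencies.}
Rotate coordinates so that $\Gamma$ contains a nonzero vector on the first axis. Superscripts will denote coordinates. Choose $\alpha_j\in[\frac14,\frac12]$ if $\omega_j\ge k_j^{(1)}$, and $\alpha_j\in[3,4]$ otherwise, in such a way that
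\begin{equation}\label{eq:dioph}
\Big|\nu_0+\sum_{j\ge1}\nu_j\alpha_j\Big|\ge T^{-C_1}
\qquad\text{for all }\nu\in\Z^{J+1}\text{ with }0<\sum_{j\ge0}|\nu_j|\le6N .
\end{equation}
This is possible with an absolute $C_1$. Indeed, for a uniformly random choice each condition fails with probability at most $8T^{-C_1}$, and there are at most $(2J+3)^{6N}$ conditions. The choice of intervals lets us define $\beta_j\ge0$ by
\[
\frac{\beta_j^2}2\Big(\frac1{\alpha_j}+\frac1{m_j-\alpha_j}\Big)=\omega_j-k_j^{(1)} .
\]

Take $n_0=(L,0)\in\Gamma$ with $L$ comparable to $T^{C_2}$, where $C_2$ is fixed in Step 4. Choose $n_j\in\Gamma$ within bounded distance of $(\alpha_jL,\beta_j\sqrt L)$, and let $n_j'=m_jn_0-n_j+k_j$. Write $\Omega(n)=\sgn(n^{(1)})|n|$. Expanding the square root gives
\[
\Omega(n_j)=n_j^{(1)}+\frac{\beta_j^2}{2\alpha_j}+O(T^CL^{-1/2}),\qquad
\Omega(n_j')=n_j'^{(1)}+\frac{\beta_j^2}{2(m_j-\alpha_j)}+O(T^CL^{-1/2}).
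\]
Here and in the rest of the proof, $C$ does not depend on $C_2$. Hence
\begin{equation}\label{eq:triad}
\Omega(n_j)+\Omega(n_j')-m_j\Omega(n_0)=\omega_j+O(T^CL^{-1/2}).
\end{equation}
Set $\theta_j(t,x)=n_j\cdot x-\Omega(n_j)t$ for $0\le j\le J$, and define the free wave
\[
w=\eps\cos\theta_0(t,x)+\eps\sum_{j=1}^J\sqrt{c_j}\,\Big(\cos\theta_j(t,x)+\cos\big(n_j'\cdot x-\Omega(n_j')t+\sigma_j\big)\Big).
\]
It depends continuously on $\zeta$. By \eqref{eq:dioph} its frequencies are distinct up to sign once $C_2$ is large, so $\|w[t]\|_{\cH^0}^2\le3\eps^2$.

\medskip\noindent\textbf{Step 4. Averaging.}
By \eqref{eq:triad} we have $w=W(t,x,\theta(t,x))+O(T^CL^{-1/2})$ on $[0,T]\times\T$. Let $q\le2N$. Then $W^q$ is a sum of at most $T^C$ bounded multiples of exponentials $e^{i\nu\cdot\theta}e^{i(k\cdot x-\omega t)}$, with $\sum|\nu_j|\le6N$ and $|k|\le T^C$. The terms with $\nu=0$ add up to $\EE W^q$. After the substitution $\theta=\theta(t,x)$, every other term has spatial frequency at least $T^{-C_1}L-T^C$. We can therefore fix $C_2$ so large that
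\[
\|w^q-\EE W^q\|_{H^{-1}}\le T^{-40},\qquad q\le2N,\quad 0\le t\le T.
\]
The case $q=2N$ and \eqref{eq:model} give $\|w^N\|_{L^2}\lesssim T^{-20}$. Expanding $e^{iw}$ and $e^{iW}$ to order $N-1$, we conclude that $\|e^{iw}-\EE e^{iW}\|_{H^{-1}}\lesssim T^{-20}$. Together with \eqref{eq:Zh} and \eqref{eq:model}, this proves the proposition with $C_0=C_2+1$.
\end{proof}

\section{Relaxation to a vacuum under a small control}\label{sec:relax}

We now study \eqref{eq:control} for $\lambda\in[\frac12,1]$. The relevant scales are
\[
\gamma=T^{-1/2},\qquad\delta=\gamma^{1/10},\qquad\ell=\log^2(1/\gamma),\qquad T_0=\ell/\gamma .
\]

\begin{definition}
A \emph{path} of duration $S\le T$ is a smooth real function $v$ on $[0,S]\times\T$, together with a complex control $\zeta\in C_c^\infty((0,S)\times\T)$, such that
\begin{equation}\label{eq:tame}
\sup_t\|\nabla_{t,x}v\|_{L^2}\lesssim1,\qquad
\sup_t\|\nabla_{t,x}^2v\|_{L^2}\lesssim\gamma^{-1},\qquad
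\sup_t\sum_{m\le2}\|\nabla_{t,x}^m\zeta\|_{L^2}\lesssim T^{20}.
\end{equation}
Its \emph{cost} is $\|\zeta\|_A$. Its \emph{defect} is the $L^1_tL^2_x$ norm of the left side of \eqref{eq:control}. The path \emph{rests} at an endpoint if $v$ is constant for times near that endpoint.
\end{definition}

\begin{proposition}\label{prop:relax}
Let $U$ be a smooth state. For large $T$ there is a path that starts at $U$ and ends by resting at a vacuum $(2\pi j,0)$ with $|j|\lesssim\ell^8/\delta$. It has duration at most $2T_0$, defect $O(\gamma^{18})$ and cost $O(\gamma^{1/32}\ell^2)$.
\end{proposition}

Fix $b\in C_c^\infty((0,T_0))$ with $0\le b\le1$, with $b=1$ on $[1/\gamma,T_0-1/\gamma]$, and with $|b'|+|b''|\lesssim\gamma$. Write $\Pi=\Pi_{\gamma^{-20}}$ and $\psi=v_t$. The control will be $\zeta=i\gamma b\,\Pi\psi+\zeta_1$. The first term is a weak feedback, and $\zeta_1$ is a sum of short smooth pulses. Equation \eqref{eq:control} becomes
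\begin{equation}\label{eq:feedback}
v_{tt}-\Delta v+\lambda\sin v+\gamma b\cos v\,\Pi\psi+\im(\zeta_1e^{iv})=0 .
\end{equation}
The nonlinear terms grow at most linearly on $\cH^1$, and $\Pi$ has finite rank. Hence smooth data give global smooth solutions. The energy
\[
E=\int_\T\tfrac12\psi^2+\tfrac12|\nabla v|^2+\lambda(1-\cos v)
\]
satisfies
\begin{equation}\label{eq:energy}
E'=-\gamma b\,\langle\cos v\,\Pi\psi,\psi\rangle-\langle\im(\zeta_1e^{iv}),\psi\rangle .
\end{equation}
Fix $R$ such that $E(U)\le R-2$ for all $\lambda\in[\frac12,1]$, and put $q(t)=\|1-\cos v(t)\|_{L^\infty}$.

\subsection{Decay near a vacuum}

Near a vacuum the feedback acts as a damping. This is true even if the solution carries a large amount of energy at high frequencies.

\begin{lemma}\label{lem:quiet}
There are $r,c>0$, depending only on $R$ and the torus, with the following property. Let $v$ solve \eqref{eq:feedback} with $\zeta_1=0$ on $I=[t_*,t_*+1]$. Assume that $E(t_*)\le R-1$, that $\|v[t_*]-(2\pi j,0)\|_{\cH^0}<r$, and that $\|\nabla\psi\|_{L^2}\le\gamma^{-1}$ on $I$. Then
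\[
E(t_*+1)\le\big(1-c\gamma b(t_*)+C\gamma^2\big)E(t_*)+C\gamma^{39},\qquad
\int_Iq\,dt\lesssim E(t_*)^{1/2},
\]
and $v[t]$ stays within $\cH^0$-distance $1$ of the same vacuum on $I$.
\end{lemma}

\begin{proof}
The implicit constants in this proof do not depend on $r$. Let $\phi=v-2\pi j$ and $E_*=E(t_*)$, and assume $\gamma\le r$. By \eqref{eq:energy} we have $|E'|\le2\gamma E$, so $E$ is comparable to $E_*$ on $I$. Gr\"onwall's inequality gives $\|\phi[t]\|_{\cH^0}\lesssim r$ on $I$. By \eqref{eq:sobolev},
\[
\int|\phi|^3\lesssim r\|\phi\|_{H^1}^2,\qquad
\|\sin\phi-\phi\|_{L^2}\lesssim r\|\phi\|_{H^1}.
\]
For small $r$, the first bound shows that $E$ is comparable to $\|\phi[t]\|_{\cH^1}^2$. The second shows that $\phi[t]$ is $O(rE_*^{1/2})$-close in $\cH^1$ to the solution of $z_{tt}-\Delta z+\lambda z=0$ with the same data.

Uniformly in $\omega\ge2^{-1/2}$ we have $\int_0^1|a_1\cos\omega t+a_2\sin\omega t|^2dt\gtrsim|a_1|^2+|a_2|^2$. We apply this to each Fourier mode of $z_t$, and use $\|(1-\Pi)\psi\|_{L^2}\lesssim\gamma^{19}$. For small $r$ this yields
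\[
\int_I\|\Pi\psi\|_{L^2}^2\,dt\ge2cE_*-C\gamma^{38},
\]
with $c$ independent of $r$. By \eqref{eq:strichartz} and interpolation,
\[
\int_Iq\,dt\le\int_I\|\phi\|_{L^\infty}dt\lesssim\min\big(r^{1/8},E_*^{1/2}\big).
\]
Finally, $E'\le-\gamma b\,(\|\Pi\psi\|_{L^2}^2-q\|\psi\|_{L^2}^2)$ and $b=b(t_*)+O(\gamma)$ on $I$. We integrate this inequality and take $r$ small.
\end{proof}

\subsection{Descent away from the vacua}

The radius $r$ is now fixed. Fix also a nonzero $\eta\in C_c^\infty((0,1))$ with $0\le\eta\le1$. Call a time $t$ \emph{active} if $\|\Pi_\ell\psi(t)\|_{L^2}\ge\ell^{-2}$. A \emph{kick} at time $t_*$ is a control
\[
\zeta_1=\delta^2\eta(t-t_*)\xi(x),\qquad\xi=\Pi_\ell\xi,\quad|\xi|\le1 .
\]

\begin{lemma}\label{lem:activate}
Let $T$ be large. Suppose that $E(t_*)\le R-1$ and that $v[t_*]$ has $\cH^0$-distance at least $r$ from every vacuum. Then one of the following holds.
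\begin{itemize}
\item The solution with $\zeta_1=0$ has an active time in $[t_*,t_*+\ell]$.
\item For some kick at $t_*$, the solution has an active time in $[t_*+1,t_*+\ell]$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:energy}, all these solutions have $E\le R$ on $[t_*,t_*+\ell]$. Suppose the lemma fails along a sequence $T\to\infty$. Translate time so that $t_*=0$. After subtracting multiples of $2\pi$ from $v$ and passing to a subsequence, the initial states converge in $\cH^0$ and $\lambda\to\lambda_*$.

On a subinterval of $[0,\ell]$ without active times, $\Pi_\ell v$ moves by at most $\ell^{-1}$ in $L^2$. Also $\|(1-\Pi_\ell)v\|_{L^2}\lesssim\ell^{-1}$. The unkicked solutions converge on $[0,1]$ to a solution of $v_{tt}-\Delta v+\lambda_*\sin v=0$, and this limit is therefore a stationary solution $v_*(x)$. It is smooth, and it is not a vacuum. A kick changes the solution by $o(1)$ on $[0,1]$. Hence both the unkicked solution $v$ and any kicked solution $\tilde v$ satisfy
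\begin{equation}\label{eq:stuck}
\sup_{0\le t\le\ell}\big(\|v(t)-v_*\|_{L^2}+\|\tilde v(t)-v_*\|_{L^2}\big)\to0 .
\end{equation}

Let $\cL=-\Delta+\lambda_*\cos v_*$. Its lowest eigenvalue is simple and has a positive eigenfunction $\varphi$. We claim that this eigenvalue is negative, by the argument of \cite{CastenHolland,Matano}. If $v_*$ is constant, it is an odd multiple of $\pi$, and the claim is clear. Otherwise some derivative of $v_*$ is a nonzero element of $\ker\cL$ with mean zero, so $0$ is an eigenvalue but not the lowest one. Denote the lowest eigenvalue by $-\mu^2$, with $\mu>0$.

Choose a fixed trigonometric polynomial $\xi$ with $|\xi|\le1$ and $\langle\im(\xi e^{iv_*}),\varphi\rangle<0$, and use it for the kick. The difference $z=\tilde v-v$ has zero initial data and satisfies
\[
z_{tt}+\cL z=F-\delta^2\eta\,\im(\xi e^{i\tilde v}),\qquad
\|F\|_{H^{-1}}\le o(1)\|z\|_{L^2}+C\gamma .
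\]
To justify the bound on $F$, write $\lambda(\sin\tilde v-\sin v)=Vz$ with $V=\lambda\int_0^1\cos(v+\tau z)\,d\tau$. By \eqref{eq:stuck} and boundedness, $V\to\lambda_*\cos v_*$ in $L^4$, uniformly in $t$. It remains to use $L^{4/3}\subset H^{-1}$ and to note that the feedback terms are $O(\gamma)$ in $L^2$.

Put $a=\langle z_t+\mu z,\varphi\rangle$. The group generated by $z_{tt}+\cL z=0$ preserves the splitting of $\cH^0$ into the line through $(\varphi,\mu\varphi)$ and the hyperplane $\{a=0\}$. By the spectral theorem, it grows at most like $e^{\mu't}$ on the hyperplane, for some $0<\mu'<\mu$. Choose an equivalent norm in which this bound holds with constant one, and let $a_\perp$ be the norm of the component of $z[t]$ in the hyperplane.

Since $\gamma=o(\delta^2)$, Duhamel's formula gives $a(1)\gtrsim\delta^2$ and $a_\perp(1)\lesssim\delta^2$. For $1\le t\le\ell$ we have, in the sense of right derivatives,
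\[
a'\ge\mu a-o(1)(|a|+a_\perp)-C\gamma,\qquad
a_\perp'\le\mu'a_\perp+o(1)(|a|+a_\perp)+C\gamma .
\]
Thus a region of the form $\{a\ge c\delta^2,\ a_\perp\le Ca\}$ contains the solution at $t=1$ and is forward invariant for large $T$. In this region $a'\ge\mu a/2$. Hence $a(\ell)\gtrsim\delta^2e^{\mu\ell/2}\to\infty$. This contradicts \eqref{eq:stuck} and the bound $E\le R$.
\end{proof}

\begin{lemma}\label{lem:pulse}
Let $t_1$ be an active time with $E(t_1)\le R$. There is a smooth control $\zeta_1$ supported in $(t_1,t_1+1)\times\T$, with $\|\zeta_1\|_{C^2_{t,x}}\lesssim\delta\ell^{12}$, for which $E(t_1+1)\le E(t_1)-c\delta\ell^{-6}$.
\end{lemma}

\begin{proof}
Let $g$ be $\Pi_\ell\psi(t_1)$ divided by its $L^2$ norm, so that $\|g\|_{H^1}+\|g\|_{L^\infty}\lesssim\ell$. Set
\[
\xi=\Pi_{\ell^4}\big(ig\,e^{-iv(t_1)}\big),\qquad
\zeta_1=\delta\,\eta\big(\ell^4(t-t_1)\big)\,\xi .
\]
Since $\|\xi\|_{L^2}\le1$, Bernstein's inequality gives the $C^2$ bound, and the energy stays bounded on $[t_1,t_1+1]$. By \eqref{eq:feedback}, $|\frac d{dt}\langle\psi,g\rangle|\lesssim\ell$. Moreover $\|ge^{-iv(t_1)}\|_{H^1}\lesssim\ell$ and $\|v(t)-v(t_1)\|_{L^2}\lesssim t-t_1$. For $0\le t-t_1\le\ell^{-4}$ it follows that
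\[
\langle\psi,g\rangle\ge\ell^{-2}-C\ell^{-3},\qquad
\|\im(\xi e^{iv(t)})-g\|_{L^2}\lesssim\ell^{-3}.
\]
By \eqref{eq:energy}, the pulse removes at least a constant times $\delta\ell^{-6}$ from the energy. The feedback adds at most $C\gamma$, which is much smaller.
\end{proof}

\subsection{Proof of Proposition \ref{prop:relax}}

\textbf{Step 1. Construction.}
Start from $v[0]=U$ and proceed in stages. Suppose that a stage begins at time $t_*$ with $E(t_*)\le R-1$. If $v[t_*]$ has $\cH^0$-distance less than $r$ from a vacuum, the stage is \emph{quiet}. It then lasts one unit of time, with $\zeta_1=0$.

Otherwise the stage is a \emph{descent}. We reach an active time by Lemma~\ref{lem:activate} and then apply Lemma~\ref{lem:pulse}. A descent lasts between $1$ and $\ell+1$ units of time, and it changes the energy by at most
\begin{equation}\label{eq:gain}
C\delta^2+C\gamma\ell-c\delta\ell^{-6}\le-\delta\ell^{-7}.
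\end{equation}
We stop at the end of the first quiet stage that begins after $T_0$.

We show by a continuity argument that $E\le R-1$ at the start of each stage, and that
\begin{equation}\label{eq:boot}
\|\psi_t\|_{L^2}+\|\nabla\psi\|_{L^2}\le\gamma^{-1}
\end{equation}
at all times. Assume that both statements hold up to some time. Then $E\le R$ up to that time, and the next two steps improve both bounds.

\medskip\noindent\textbf{Step 2. The energy.}
There are at most $T_0+2$ quiet stages. By Lemma~\ref{lem:quiet} they increase the energy by $O(\gamma^2T_0)=o(1)$ in total. Hence $E\le R-2+o(1)$ at the start of each stage. By \eqref{eq:gain} there are $O(\ell^7/\delta)$ descents, of total duration $O(\ell^8/\delta)=o(1/\gamma)$. In particular the construction ends before time $2T_0$. Iterating Lemma~\ref{lem:quiet} gives, at the start of each stage,
\begin{equation}\label{eq:decay}
E(t_*)\lesssim e^{-c\gamma t_*}+\gamma^{36}.
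\end{equation}
We use the bound $q\le2$ during descents and during the current stage, and Lemma~\ref{lem:quiet} during completed quiet stages. With \eqref{eq:decay} this gives
\begin{equation}\label{eq:q}
\gamma\int q\,dt\lesssim1 .
\end{equation}

\medskip\noindent\textbf{Step 3. Second derivatives.}
Differentiating \eqref{eq:feedback} in time gives
\begin{equation}\label{eq:psi}
\psi_{tt}-\Delta\psi+\lambda\cos v\,\psi=G,
\end{equation}
where
\[
G=-\gamma b\cos v\,\Pi\psi_t+\gamma b\sin v\,\psi\,\Pi\psi-\gamma b'\cos v\,\Pi\psi-\partial_t\im(\zeta_1e^{iv}).
\]
By \eqref{eq:sobolev} and \eqref{eq:boot}, each term of $G$ is $O(1)$ in $L^2$. The state $\psi[t]$ is $O(1)$ in $\cH^0$ and $O(\gamma^{-1})$ in $\cH^1$. Thus \eqref{eq:strichartz} gives $\int_I\|\psi\|_{L^\infty}dt\lesssim\gamma^{-7/8}$ whenever $|I|\le1$.

We use a modified energy, in the manner of \cite{PTV}:
\[
Y=\|\psi_t\|_{L^2}^2+\|\nabla\psi\|_{L^2}^2+\lambda\int\cos v\,\psi^2+2R .
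\]
It dominates the sum of its first two terms, and $Y'=-\lambda\int\sin v\,\psi^3+2\langle G,\psi_t\rangle$. The first term of $G$ contributes at most $2\gamma qY$, because $\langle\Pi\psi_t,\psi_t\rangle\ge0$. The cubic integral and the next two terms of $G$ contribute $O(\|\psi\|_{L^\infty})$, by \eqref{eq:boot}. The last term of $G$ vanishes outside the descents. Therefore
\[
Y'\le2\gamma qY+C\|\psi\|_{L^\infty}+C\gamma^{-1}\mathbf 1_{\text{descents}} .
\]
Gr\"onwall's inequality and \eqref{eq:q} yield $Y\lesssim\gamma^{-7/8}T_0+\gamma^{-1}\ell^8/\delta$. That is,
\begin{equation}\label{eq:K}
\|\psi_t\|_{L^2}+\|\nabla\psi\|_{L^2}\lesssim K,\qquad K=\gamma^{-15/16}\ell^{1/2}.
\end{equation}
This improves \eqref{eq:boot} and closes the continuity argument. By \eqref{eq:feedback} we also have $\|\Delta v\|_{L^2}\lesssim K$. The bounds \eqref{eq:tame} follow; for the last one we use \eqref{eq:psi} and the fact that $\Pi\Delta$ has norm at most $\gamma^{-40}=T^{20}$ on $L^2$.

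\medskip\noindent\textbf{Step 4. The cost.}
The kicks and pulses have disjoint supports in time, so their squared $H^2_{t,x}$ norms add. By \eqref{eq:wiener},
\[
\|\zeta_1\|_A\lesssim(\ell^7/\delta)^{1/2}\,\delta\ell^{12}\le\gamma^{1/20}\ell^{16}.
\]

For the feedback, let $a_k=\hat\psi(k)+i|k|\hat v(k)$. Then $2\hat\psi(k)=a_k+\overline{a_{-k}}$, and
\[
\sum|a_k|^2\lesssim1,\qquad\sum\langle k\rangle^2|a_k|^2\lesssim K^2,\qquad
a_k'-i|k|a_k=\hat F(k),
\]
where $F=v_{tt}-\Delta v$. By \eqref{eq:feedback}, \eqref{eq:sobolev} and \eqref{eq:K}, we have $\|F\|_{H^1}\lesssim1+\gamma K\lesssim1$. Put
\[
A_k=\|ba_k\|_{L^2_t},\qquad B_k=\|(ba_k)'-i|k|ba_k\|_{L^2_t}=\|b\hat F(k)+b'a_k\|_{L^2_t}.
\]
A dyadic shell $M\le\langle k\rangle<2M$ contains $O(M^2)$ frequencies, and on it
\[
\sum A_k^2\lesssim T_0\min(1,K^2M^{-2}),\qquad\sum B_k^2\lesssim T_0M^{-2}.
\]
By \eqref{eq:carlson} and H\"older's inequality, the sum of $\|ba_k\|_A$ over the shell is at most a constant times
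\[
M\Big(\sum A_k^2\Big)^{1/4}\Big(\sum B_k^2\Big)^{1/4}\lesssim T_0^{1/2}\min(M,K)^{1/2}.
\]
The projection $\Pi$ retains $O(\ell)$ shells. Hence
\[
\|\gamma b\,\Pi\psi\|_A\lesssim\gamma\,\ell\,T_0^{1/2}K^{1/2}\le\gamma^{1/32}\ell^2 .
\]

\medskip\noindent\textbf{Step 5. The endpoint.}
Consecutive quiet stages take place near the same vacuum, and the mean of $v$ moves with bounded speed during descents. So the final vacuum has $|j|\lesssim\ell^8/\delta$. During the last stage $\zeta=0$. By \eqref{eq:decay} and the proof of Lemma~\ref{lem:quiet}, the function $\phi=v-2\pi j$ satisfies $\|\phi[t]\|_{\cH^1}\lesssim\gamma^{18}$ there. On this stage we multiply $\phi$ by a smooth function of time that equals $1$ near the beginning and $0$ near the end. The path then rests at the vacuum, and its defect is $O(\gamma^{18})$. \qed

\section{Approximate connecting orbits}\label{sec:paths}

Two states may relax to different vacua. To pass between vacua we use the spatially homogeneous dynamics, which is that of a pendulum.

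\begin{lemma}\label{lem:pendulum}
There is a path from $(0,0)$ to $(2\pi,0)$ that rests at both ends. It has duration $2T_0$, defect $O(\gamma^{18})$ and cost $O(\gamma^{1/2}\ell^{1/2})$.
\end{lemma}

\begin{proof}
Let $y''+\gamma y'+\lambda\sin y=0$ with $y(0)=\pi-\gamma^{18}$ and $y'(0)=0$. This is \eqref{eq:control} with $\zeta=i\gamma y'e^{-iy}$. The energy $E=\frac12y'^2+\lambda(1-\cos y)$ satisfies $E'=-\gamma y'^2$ and $2\lambda-E(0)\gtrsim\gamma^{36}$. In particular $|y|<\pi$ for all $t\ge0$.

Let $d(t)$ be the distance from $(y,y')$ to the set of equilibria $\pi\Z\times\{0\}$. Then
\[
\int_t^{t+1}y'^2\gtrsim d(t)^2\gtrsim E(t)\big(2\lambda-E(t)\big).
\]
The first inequality follows by linearization near the equilibria and by compactness elsewhere. Thus $E$ decreases by at least $c\gamma E(2\lambda-E)$ in each unit of time. It takes time $O(\gamma^{-1}\log(1/\gamma))$ to fall to $\lambda$, and a comparable time to fall to $\gamma^{36}$. Both times are $o(T_0)$.

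The solution is therefore $O(\gamma^{18})$-close to $(\pi,0)$ on $[0,1]$, and to $(0,0)$ on $[T_0-1,T_0]$. On these two intervals we cut off both $\zeta$ and the deviation of $y$ from the equilibrium. This gives a path from $(\pi,0)$ to $(0,0)$ that rests at both ends and has defect $O(\gamma^{18})$. By \eqref{eq:wiener} its cost is $O(\gamma T_0^{1/2})$.

Equation \eqref{eq:control} is invariant under time reversal and under $(v,\zeta)\mapsto(2\pi-v,\bar\zeta)$. We follow the reversed path from $0$ to $\pi$, and then the reflected path from $\pi$ to $2\pi$.
\end{proof}

\begin{proposition}\label{prop:path}
Let $U_0,U_1$ be smooth states. For all large $T$ and all $\lambda\in[\frac12,1]$, there is a path from $U_0$ to $U_1$ of duration exactly $T$, with defect at most $T^{-7}$ and cost at most $T^{-1/80}$.
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop:relax} to $U_0$. Apply it also to $U_1$ with its velocity reversed, and reverse the resulting path in time. Join the two vacua by $O(\ell^8/\delta)$ shifted, and possibly reversed, copies of the path in Lemma~\ref{lem:pendulum}.

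The total duration is $O(\ell^9\gamma^{-11/10})=o(T)$, and we fill the remaining time by resting at a vacuum. The total defect is $O(\gamma^{17})$. The Wiener norm is invariant under translation and reversal of time, so the total cost is
\[
O\big(\gamma^{1/32}\ell^2+\gamma^{2/5}\ell^9\big).
\]
The stated bounds follow from $\gamma=T^{-1/2}$.
\end{proof}

\section{Proof of Theorem \ref{thm:connect}}\label{sec:proof}

Let $(v,\zeta)$ be the path of Proposition~\ref{prop:path} with $\lambda=\lambda_T$, and let $\rho$ be the left side of \eqref{eq:control}. The errors made so far are polynomially small in $T$, whereas the flow may amplify them by $e^{CT}$. We therefore add to $\zeta$ a small correction that stabilizes the low modes. This correction has to be encoded in the initial data, and we find it by a fixed point argument.

\paragraph{Step 1. A family of corrections.}
Divide $[0,T]$ into intervals $I_n=[t_n,t_{n+1}]$ of equal length $\tau\in[\frac1{16},\frac18]$. Let $\chi_n$ be translates of one smooth function, with bounded derivatives, such that $\chi_n=1$ near $t_n$ and $\chi_n=0$ near $t_{n+1}$. Write $P=\partial_t^2-\Delta+1$. The flow of $Pz=0$ is an isometry of $\cH^0$.

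Let $\mathcal B$ be the set of sequences $p=(p_n)$ with $p_n\in\Pi_T\cH^0$ and $\|p_n\|_{\cH^0}\le T^{-6}$. This is a compact convex subset of a finite-dimensional space. For $p\in\mathcal B$, let $y_n$ solve $Py_n=0$ with $y_n[t_n]=p_n$, and define
\[
f_p=P(\chi_ny_n)\quad\text{on }I_n,\qquad\zeta_p=-if_pe^{-iv}.
\]
The function $f_p$ vanishes near each $t_n$, and Bernstein's inequality gives $\|f_p\|_{C^2_{t,x}}\lesssim T^4T^{-6}$. By \eqref{eq:tame} and \eqref{eq:sobolev}, the norm of $e^{-iv}$ in $H^2((0,T)\times\T)$ is $O(T)$. Hence $\|\zeta_p\|_{H^2_{t,x}}\lesssim T^{-1}$. Since $\eps^5=T^{-1/100}$, it follows that $\zeta+\zeta_p\in\cZ$.

Let $w_p$ be the free wave that Proposition~\ref{prop:waves} assigns to $\zeta+\zeta_p$. The function $u=v+w_p+z$ solves \eqref{eq:SG} exactly when
\begin{equation}\label{eq:remainder}
Pz=\mathcal N_p(z)+\rho_p+f_p,
\end{equation}
where
\[
\mathcal N_p(z)=z-\sin(v+w_p+z)+\sin(v+w_p),\qquad
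\rho_p=-\rho-\im\big((e^{iw_p}-\lambda_T-\zeta-\zeta_p)e^{iv}\big).
\]
Clearly $\|\mathcal N_p(z)\|_{L^2}\le2\|z\|_{L^2}$. The function $e^{iw_p}-\lambda_T-\zeta-\zeta_p$ is bounded, and its $H^{-1}$ norm is at most $T^{-18}$. So its $H^{-1/2}$ norm is $O(T^{-9})$. By the product estimate in \eqref{eq:sobolev} and duality, its product with $e^{iv}$ is $O(T^{-9})$ in $H^{-1}$. Therefore
\begin{equation}\label{eq:rho}
\int_0^T\|\rho_p\|_{H^{-1}}\,dt\le2T^{-7}.
\end{equation}

\paragraph{Step 2. An auxiliary feedback problem.}
Given $p\in\mathcal B$, we define a function $z$ and a new sequence $p'$ by induction. Start from $z[0]=0$. At time $t_n$ set $p_n'=\Pi_Tz[t_n]$, and on $I_n$ solve
\begin{equation}\label{eq:auxiliary}
Pz=\mathcal N_p(z)+\rho_p+f_{p'} .
\end{equation}
The nonlinearity is globally Lipschitz, so $z$ is well defined and $p\mapsto p'$ is continuous. Put
\[
m_n=\max\big(\|\Pi_Tz[t_n]\|_{\cH^0},\ \|(1-\Pi_T)z[t_n]\|_{\cH^0}\big),\qquad
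e_n=\int_{I_n}\|\rho_p\|_{H^{-1}}\,dt .
\]

Let $\tilde y_n$ solve $P\tilde y_n=0$ with $\tilde y_n[t_n]=p_n'$. The function $z-\chi_n\tilde y_n$ has data $(1-\Pi_T)z[t_n]$ at $t_n$, has the same state as $z$ at $t_{n+1}$, and satisfies $P(z-\chi_n\tilde y_n)=\mathcal N_p(z)+\rho_p$. We may take $0\le\chi_n\le1$. With $S_n=\sup_{I_n}\|z\|_{L^2}$, Duhamel's formula then gives $S_n\le2m_n+2\tau S_n+e_n$, and so $S_n\le4m_n+2e_n$. The same formula gives
\begin{align*}
\|\Pi_Tz[t_{n+1}]\|_{\cH^0}&\le2\tau S_n+e_n\le m_n+2e_n,\\
\|(1-\Pi_T)z[t_{n+1}]\|_{\cH^0}&\le m_n+2\tau T^{-1}S_n+e_n\le(1+8\tau/T)\,m_n+2e_n .
\end{align*}
In the second line we used that $1-\Pi_T$ maps $L^2$ to $H^{-1}$ with norm at most $T^{-1}$. There are $T/\tau$ intervals, so \eqref{eq:rho} yields
\[
m_n\le4e^8T^{-7}\le T^{-6}\qquad\text{for all }n .
\]

\paragraph{Step 3. The exact solution.}
The map $p\mapsto p'$ sends $\mathcal B$ into itself, so it has a fixed point by Brouwer's theorem. At a fixed point, \eqref{eq:auxiliary} coincides with \eqref{eq:remainder}. Hence $u=v+w_p+z$ solves \eqref{eq:SG}. Its initial state $U_0+w_p[0]$ is smooth, and
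\[
\|u[0]-U_0\|_{\cH^0}+\|u[T]-U_1\|_{\cH^0}\lesssim T^{-1/500}.
\]
The frequencies of $w_p$ are at most $T^{C_0}$, so the conserved energy of $u$ is $O(T^{2C_0})$. The same two differences are therefore $O(T^{C_0})$ in $\cH^1$. Set
\[
s_0=\frac1{2000\,(C_0+1)} .
\]
By interpolation, the differences are $O(T^{-3/2000})$ in $\cH^{s_0}$. This proves Theorem~\ref{thm:connect}, and with it Theorem~\ref{thm:mixing}. \qed

\begin{proof}[Proof of Corollary \ref{cor:generic}]
Let $(\mathcal U_m)$ be a countable basis of nonempty open sets of $\cH^s$. By Theorem~\ref{thm:mixing}, the open sets $\bigcup_{t\ge n}\Phi_{-t}(\mathcal U_m)$ and $\bigcup_{t\ge n}\Phi_t(\mathcal U_m)$ are dense for all $m$ and $n$. By Baire's theorem their intersection is a dense $G_\delta$ set, which proves the first statement.

For the second we use the argument that \cite{JLT} applies to homoclinic orbits. If $U$ belongs to the $G_\delta$ set, its orbit accumulates at $0$ in both time directions. Monotonicity and continuity give $F(0)\ge F(U)\ge F(0)$. So $F$ is constant on a dense set, and hence everywhere.
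\end{proof}

\section{Open Questions}\label{sec:open}

\begin{enumerate}
\item Is the flow topologically mixing on $\cH^s$ for every $s<1/2$? Our proof treats the high-frequency waves as free. Near $s=1/2$ one would presumably have to follow the effect of the rest of the solution on them.

\item Does Theorem~\ref{thm:mixing} hold on tori of dimension $d\ge3$? The construction in Section~\ref{sec:waves} needs only one direction transverse to $n_0$. The obstacle is the cost estimate in Section~\ref{sec:relax}, which uses the two-dimensional Strichartz estimate and the number of frequencies in a dyadic shell.

\item Which other nonlinearities give mixing flows on Sobolev spaces of positive order? We used the addition formula for the sine to obtain the simple system \eqref{eq:control}.

\item Are there orbits in $\cH^1$ that are dense in a component of a level set of energy and momentum? The waves $w$ have energy tending to infinity with $T$, so a different source of control would be needed.

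\item Does the flow on $\cH^s$ have an ergodic invariant probability measure of full support?
\end{enumerate}

\appendix
\section{List of parameters}\label{sec:parameters}

\begin{center}
\begin{tabular}{lll}
\hline
Symbol & Value & Role\\
\hline
$\eps$ & $T^{-1/500}$ & size of the free wave in $\cH^0$\\
$\lambda_T$ & $e^{-\eps^2/2}J_0(\eps)$ & coupling constant after averaging\\
$L$ & comparable to $T^{C_2}$ & frequency of the free wave\\
$\gamma$ & $T^{-1/2}$ & strength of the feedback\\
$\delta$, $\delta^2$ & $\gamma^{1/10}$, $\gamma^{1/5}$ & strength of a pulse and of a kick\\
$\ell$ & $\log^2(1/\gamma)$ & waiting time in a descent\\
$T_0$ & $\ell/\gamma$ & relaxation time\\
$K$ & $\gamma^{-15/16}\ell^{1/2}$ & bound on second derivatives during relaxation\\
\hline
\end{tabular}
\end{center}

\begin{thebibliography}{99}

\bibitem{BertiBolle} M.~Berti and P.~Bolle. \emph{Quasi-Periodic Solutions of Nonlinear Wave Equations on the $d$-Dimensional Torus}. EMS Monographs in Mathematics, 2020.

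\bibitem{Bourgain} J.~Bourgain. Problems in Hamiltonian PDE's. \emph{Geom. Funct. Anal.}, Special Volume, Part I:32--56, 2000.

\bibitem{CastenHolland} R.~G. Casten and C.~J. Holland. Instability results for reaction diffusion equations with Neumann boundary conditions. \emph{J. Differential Equations}, 27:266--273, 1978.

\bibitem{Christ} M.~Christ. Nonuniqueness of weak solutions of the nonlinear Schr\"odinger equation. arXiv:math/0503366, 2005.

\bibitem{CKSTT} J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka, and T.~Tao. Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation. \emph{Invent. Math.}, 181:39--113, 2010.

\bibitem{Ehrenfest} P.~Ehrenfest and T.~Ehrenfest. Begriffliche Grundlagen der statistischen Auffassung in der Mechanik. In \emph{Encyklop\"adie der mathematischen Wissenschaften}, vol.~IV. Teubner, 1911.

\bibitem{FeolaMassetti} R.~Feola and J.~E. Massetti. On the control of high Sobolev norms for the wave equation on $\mathbb T^d$ over exponentially long times. arXiv:2606.15939, 2026.

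\bibitem{FPU} E.~Fermi, J.~Pasta, and S.~Ulam. Studies of nonlinear problems I. Los Alamos Report LA-1940, 1955.

\bibitem{FoiasProdi} C.~Foias and G.~Prodi. Sur le comportement global des solutions non-stationnaires des \'equations de Navier--Stokes en dimension 2. \emph{Rend. Sem. Mat. Univ. Padova}, 39:1--34, 1967.

\bibitem{Friedlander} L.~Friedlander. An invariant measure for the equation $u_{tt}-u_{xx}+u^3=0$. \emph{Comm. Math. Phys.}, 98:1--16, 1985.

\bibitem{GGMP} F.~Giuliani, M.~Guardia, P.~Martin, and S.~Pasquali. Chaotic-like transfers of energy in Hamiltonian PDEs. \emph{Comm. Math. Phys.}, 384:1227--1290, 2021.

\bibitem{GuardiaKaloshin} M.~Guardia and V.~Kaloshin. Growth of Sobolev norms in the cubic defocusing nonlinear Schr\"odinger equation. \emph{J. Eur. Math. Soc.}, 17:71--149, 2015.

\bibitem{Hani} Z.~Hani. Long-time instability and unbounded Sobolev orbits for some periodic nonlinear Schr\"odinger equations. \emph{Arch. Ration. Mech. Anal.}, 211:929--964, 2014.

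\bibitem{Herman} M.~Herman. Some open problems in dynamical systems. \emph{Doc. Math.}, Extra Vol.~ICM II:797--808, 1998.

\bibitem{JLT} J.~Jaquette, J.-P. Lessard, and A.~Takayasu. Global dynamics in nonconservative nonlinear Schr\"odinger equations. \emph{Adv. Math.}, 398:108234, 2022.

\bibitem{JMR} J.-L. Joly, G.~M\'etivier, and J.~Rauch. Trilinear compensated compactness and nonlinear geometric optics. \emph{Ann. of Math.}, 142:121--169, 1995.

\bibitem{JolyLaurent} R.~Joly and C.~Laurent. A note on the semiglobal controllability of the semilinear wave equation. \emph{SIAM J. Control Optim.}, 52:439--450, 2014.

\bibitem{JQ} V.~Jurdjevic and J.~P. Quinn. Controllability and stability. \emph{J. Differential Equations}, 28:381--389, 1978.

\bibitem{LRS} J.~L. Lebowitz, H.~A. Rose, and E.~R. Speer. Statistical mechanics of the nonlinear Schr\"odinger equation. \emph{J. Stat. Phys.}, 50:657--687, 1988.

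\bibitem{Matano} H.~Matano. Asymptotic behavior and stability of solutions of semilinear diffusion equations. \emph{Publ. Res. Inst. Math. Sci.}, 15:401--454, 1979.

\bibitem{McKeanVaninsky} H.~P. McKean and K.~L. Vaninsky. Statistical mechanics of nonlinear wave equations. In \emph{Trends and Perspectives in Applied Mathematics}, pages 239--264. Springer, 1994.

\bibitem{PTV} F.~Planchon, N.~Tzvetkov, and N.~Visciglia. On the growth of Sobolev norms for NLS on 2- and 3-dimensional manifolds. \emph{Anal. PDE}, 10:1123--1147, 2017.

\bibitem{Strichartz} R.~S. Strichartz. Restrictions of Fourier transforms to quadratic surfaces and decay of solutions of wave equations. \emph{Duke Math. J.}, 44:705--714, 1977.

\end{thebibliography}

\end{document}
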